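\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Tor}{\mathbb T}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}

\title[A B\'ezout bound for nodal lines]
{A near-optimal B\'ezout bound for nodal lines\\ on smooth surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u$ and $v$ be Laplace eigenfunctions with frequencies $1\le\lambda\le\mu$ on a smooth closed surface. We prove that the number of points where their nodal lines cross at an angle at least $\theta$ is at most
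$$C_\e(\mu/\theta)^\e\,\lambda\mu$$
for every $\e>0$. This answers the B\'ezout form of a problem of Arnold on surfaces, up to the factor $\mu^\e$. Tangencies have to be excluded, and in higher dimensions no bound holds even for orthogonal intersections.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth closed connected Riemannian surface, and let $u,v$ be nonzero real functions with
\begin{equation}\label{eq:eigen}
 -\Delta_gu=\lambda^2u,\qquad -\Delta_gv=\mu^2v,\qquad 1\le\lambda\le\mu.
\end{equation}
We count the common zeros of $u$ and $v$. For $0<\theta\le1$, put
\begin{equation*}
 \I_\theta(u,v)=\big\{p\in M:\ u(p)=v(p)=0,\ \
 |\nabla u\wedge\nabla v|(p)\ge\theta\,|\nabla u(p)|\,|\nabla v(p)|\big\}.
\end{equation*}
A common zero is left out only if both nodal sets are regular there and the sine of the angle between them is less than $\theta$. No lower bound is imposed on the size of the gradients.

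Our main result is the following estimate.

\begin{theorem}\label{thm:main}
Let $u,v$ satisfy \eqref{eq:eigen}. For all $\e>0$ and $0<\theta\le1$,
\begin{equation}\label{eq:main}
 \#\I_\theta(u,v)\le C\,(\mu/\theta)^\e\,\lambda\mu,
\end{equation}
where $C$ depends only on $(M,g)$ and $\e$. In particular, for each fixed $k$, the nodal lines cross at an angle at least $\mu^{-k}$ in $O(\lambda\mu^{1+\e})$ points.
\end{theorem}

The functions $\sin\lambda x$ and $\sin\mu y$ on the flat torus have $4\lambda\mu$ orthogonal crossings, so neither exponent can be lowered. We do not know whether the factor $\mu^\e$ can be removed. The same proof applies when one nodal set is replaced by a fixed curve. For a curve $\Gamma$ with unit tangent $t$, put
\begin{equation*}
 \J_\theta(\Gamma,v)=\big\{p\in\Gamma:\ v(p)=0,\ \ |\partial_tv(p)|\ge\theta|\nabla v(p)|\big\}.
\end{equation*}

\begin{theorem}\label{thm:curve}
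Let $\Gamma\subset M$ be a compact smooth embedded curve, and let $v$ be as in \eqref{eq:eigen}. For all $\e>0$ and $0<\theta\le1$,
\begin{equation*}
 \#\J_\theta(\Gamma,v)\le C\,(\mu/\theta)^\e\,\mu,
\end{equation*}
where $C$ depends only on $(M,g)$, $\Gamma$ and $\e$.
\end{theorem}

Arnold \cite[Problem 2003-10]{Arnold} asked for an extension of Courant's nodal domain theorem to systems, whose zero sets have codimension greater than one. The question is open-ended. On the round sphere eigenfunctions are polynomials, and B\'ezout's theorem applies to their common zeros. This leads to the following form of the question; compare \cite[Section 1.3]{BPPPSS}.

\begin{problem}\label{prob}
Let $u_1,\dots,u_n$ be eigenfunctions with frequencies $\lambda_1,\dots,\lambda_n$ on a closed $n$-manifold. To what extent is the number of their common zeros bounded by $\lambda_1\cdots\lambda_n$?
\end{problem}

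Theorem~\ref{thm:main} gives a positive answer for $n=2$. The next theorem explains the restrictions on the angle and on the dimension. Here $\Tor=\R/2\pi\mathbb Z$.

\begin{theorem}\label{thm:examples}
\emph{(i)} For every $m$, every $C^\infty$ neighborhood of the flat metric on $\Tor^2$ contains a real-analytic metric with two eigenfunctions of frequency less than $4$ that have at least $m$ transversal common zeros.

\emph{(ii)} For every $n\ge3$ there are a smooth metric on $\Tor^n$ and $n$ eigenfunctions of frequency $1$ with infinitely many common zeros at which their gradients are nonzero and pairwise orthogonal.
\end{theorem}

We turn to earlier work. On spheres and on certain homogeneous spaces, the average number of common zeros was studied by Gichev \cite{Gichev} and by Akhiezer and Kazarnovskii \cite{AK}. Away from the algebraic setting there are obstructions. Cornalba and Shiffman \cite{CS} showed that the growth of two entire functions does not control the number of their common zeros. Buhovsky, Logunov and Sodin \cite{BLS} found eigenfunctions on a smooth torus with infinitely many isolated critical points.

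The closest result to ours is the coarse B\'ezout theorem of Buhovsky, Payette, I.~Polterovich, L.~Polterovich, Shelukhin and Stojisavljevi\'c \cite[Theorem~1.5]{BPPPSS}, which holds in all dimensions and for sums of eigenfunctions. On a surface, for $L^2$-normalized $u,v$ and $\delta\le1$, it says that $O(\delta^{-\e}\mu^2)$ components of $\{u^2+v^2<\delta^2\}$ contain a common zero. A version with the product of the frequencies is proposed in \cite[Conjecture~1.6]{BPPPSS}; see Remark~\ref{rmk:coarse}. The coarse count does not separate zeros in a region where both functions are exponentially small, or zeros that cluster near a singular point. Theorem~\ref{thm:main} counts these individually. We know of no earlier bound of B\'ezout order for $\#\I_\theta(u,v)$ on general surfaces, even for $\theta=1$ and analytic $g$.

For a fixed curve, Toth and Zelditch \cite{TZ09,TZ} proved that $v$ has $O(\mu)$ zeros on $\Gamma$ if $g$ and $\Gamma$ are analytic and $\Gamma$ is good, which means that $v|_\Gamma$ has an exponential lower bound. Goodness is known for special curves \cite{BR,Jung}. Theorem~\ref{thm:curve} assumes neither analyticity nor goodness. For a single eigenfunction on a smooth surface, the sharp bound for the nodal length was recently proved in \cite{OAI}, and Xie, Yau and Zhang \cite{XYZ} obtained the sharp bound for the number of zeros of high order. We do not use these two results.

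The proof has two parts. In Section~\ref{sec:growth} we show that, under subdivision of a square, the local growth of $(\nabla u,\lambda u)$ is distributed like that of a holomorphic function. This controls all squares down to a side length that is a fixed power of $\theta/\mu$. The remaining squares may contain clusters of almost singular points at arbitrarily small scales. In Section~\ref{sec:straight} we show that, on such a square, an almost isometric map takes the nodal set to an algebraic curve whose degree is comparable to the doubling index, up to a logarithm. This is the main new step. In Section~\ref{sec:count} we apply B\'ezout's inequality to that curve and prove Theorems~\ref{thm:main} and~\ref{thm:curve}. Theorem~\ref{thm:examples} is proved in Section~\ref{sec:examples}.

Several of the tools have a long history. The logarithm of the gradient was used as a planar potential by Alessandrini \cite{Ale} and Dong \cite{Dong}. Carleman estimates and the subdivision of squares according to growth go back to Donnelly and Fefferman \cite{DF88,DF90}, and were developed in \cite{NPS,Logunov}. The distribution of local growth also governs the length problem solved in \cite{OAI}, and we claim no novelty for the mechanism of Section~\ref{sec:growth}. The quasiconformal reduction to a harmonic function is taken from Nazarov, Polterovich and Sodin \cite{NPS}. By itself it gives only H\"older control of the change of variables, which does not preserve angles. Polynomial approximation followed by B\'ezout's inequality was used for critical sets of harmonic functions by Shen and Zhuge \cite{SZ}. On regular squares we use a one-dimensional case of Yomdin's count of oscillations \cite{Yomdin}.

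\section{Growth on subsquares}\label{sec:growth}

We identify $\R^2$ with $\C$ and write $B_r=B_r(0)$. Choose finitely many isothermal charts, each defined near $\overline{B_{100}}$, so that the images of the interior of $Q_0=[-\frac12,\frac12]^2$ cover $M$. We work in one of them. Angles are then Euclidean, and
\begin{equation*}
 \Delta u+\lambda^2\rho u=0
\end{equation*}
for a smooth positive function $\rho$. Constants may depend on $\rho$ unless they are called absolute.

Let $W_u=(\nabla u,\lambda u)$. For a closed square $Q\subset Q_0$ with center $z_Q$ and side $\ell$, define
\begin{equation*}
 D_u(Q)=\log\frac{\sup_{B_{100\ell}(z_Q)}|W_u|}{\sup_{B_\ell(z_Q)}|W_u|},
 \qquad N_u(Q)=D_u(Q)+K\lambda\ell .
\end{equation*}
The constant $K\ge1$ is chosen in Lemma~\ref{lem:step}. The doubling inequality of Donnelly and Fefferman \cite[Theorem~4.2]{DF88} implies $\sup_M|u|\le e^{C\lambda}\sup_{B_1}|u|$. Since $|\nabla u|\le C\lambda\sup_M|u|$, we get
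\begin{equation}\label{eq:top}
 K\lambda\le N_u(Q_0)\le(C+K)\lambda .
\end{equation}

To rescale $Q$ means to pass to $U(z)=u(z_Q+\ell z)$. With $\kappa=\lambda\ell$, $\varrho(z)=\rho(z_Q+\ell z)$ and $W=(\nabla U,\kappa U)$, we have
\begin{equation}\label{eq:rescaled}
 \Delta U+\kappa^2\varrho U=0,\qquad |\Delta W+\kappa^2\varrho W|\le C\kappa|W|\qquad\text{in }B_{100}.
\end{equation}
All derivatives of $\varrho$ are bounded independently of $Q$.

\begin{lemma}\label{lem:small}
There is $c_0\in(0,1)$, independent of $K$, such that if $N_u(Q)<c_0$, then
\begin{equation}\label{eq:regular}
 |W_u(z)-W_u(z')|\le\tfrac1{10}|W_u(z')|,\qquad
 |\nabla^kW_u(z)|\le C_k\ell^{-k}|W_u(z')|
\end{equation}
for all $z,z'\in B_{50\ell}(z_Q)$ and $k\ge1$.
\end{lemma}

\begin{proof}
Rescale $Q$ and normalize $\sup_{B_{100}}|W|=1$. Then $\kappa\le c_0$ and $\sup_{B_1}|W|\ge e^{-c_0}$. Elliptic estimates bound all derivatives of $W$ on compact subsets of $B_{100}$. As $c_0\to0$, every limit of such $W$ is harmonic and its length attains the maximal value $1$ in $\overline{B_1}$. It is therefore a constant unit vector. Both estimates follow for small $c_0$.
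\end{proof}

We need a standard Carleman estimate. Its short proof shows where the dimension enters.

\begin{lemma}\label{lem:carleman}
Let $\psi$ be smooth near $x_0$, with $\nabla\psi(x_0)\ne0$ and $\Delta\psi(x_0)>0$. Let $\tau_j\to\infty$, and let $V_j$ be real functions with $\|V_j\|_{C^1}=o(\tau_j^2)$. There are $c>0$ and a disk $B$ centered at $x_0$ such that
\begin{equation*}
 \|e^{\tau_j\psi}(\Delta+V_j)w\|_2^2\ge c\,\tau_j^3\,\|e^{\tau_j\psi}w\|_2^2
\end{equation*}
for all large $j$ and all real $w\in C_0^\infty(B)$.
\end{lemma}

\begin{proof}
We drop the index $j$. Put $f=e^{\tau\psi}w$ and assume $\|f\|_2=1$. Then $e^{\tau\psi}(\Delta+V)w=S_1f+S_2f$, where
\[
 S_1=\Delta+\tau^2|\nabla\psi|^2+V,\qquad S_2=-\tau(2\nabla\psi\cdot\nabla+\Delta\psi).
\]
We may assume $\|S_1f+S_2f\|_2^2\le\tau^3$. Since $S_2$ is antisymmetric, $|\langle S_1f,f\rangle|\le\tau^{3/2}$, and so
\begin{equation}\label{eq:energy}
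 \|\nabla f\|_2^2=\tau^2\int|\nabla\psi|^2f^2+o(\tau^2).
\end{equation}
Integration by parts gives
\begin{equation}\label{eq:commutator}
 2\langle S_1f,S_2f\rangle=4\tau\int\nabla^2\psi(\nabla f,\nabla f)
 +4\tau^3\int\nabla^2\psi(\nabla\psi,\nabla\psi)f^2+o(\tau^3).
\end{equation}
The right side is $O(\tau^3)$. Hence $\|S_2f\|_2^2=O(\tau^3)$ and $\|\nabla\psi\cdot\nabla f\|_2=o(\tau)$.

Rotate so that $\nabla\psi(x_0)=(a,0)$, and let $r$ be the radius of $B$. The last bound and \eqref{eq:energy} give
\[
 \|\partial_1f\|_2\le(Cr+o(1))\tau,\qquad \|\partial_2f\|_2^2=(a^2+O(r)+o(1))\tau^2.
\]
Thus \eqref{eq:commutator} equals $4\tau^3\big(a^2\Delta\psi(x_0)+O(r)+o(1)\big)$. It is a lower bound for $\|S_1f+S_2f\|_2^2$, so it suffices to take $r$ small.
\end{proof}

Given an integer $A\ge200$, the children of a square $Q$ are the $A^2$ equal squares into which it is divided.

\begin{lemma}\label{lem:step}
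There is an absolute constant $C_1$ with the following property. For every $A\ge200$ one can choose $K$ so that, whenever $N_u(Q)\ge c_0$, there is a positive measure $\nu$ of mass at most $C_1N_u(Q)$ such that
\begin{equation}\label{eq:step}
 N_u(Q')\le\int\frac{\ell'}{\ell'+|z_{Q'}-y|}\,d\nu(y),\qquad \ell'=\ell/A,
\end{equation}
for every child $Q'$ of $Q$.
\end{lemma}

\begin{proof}
Fix $A$, and suppose that the conclusion fails for eigenfunctions $u_j$, squares $Q_j$ and constants $K_j\to\infty$. Write $N_j=N_{u_j}(Q_j)$. Rescale $Q_j$ and normalize $\sup_{B_{100}}|W_j|=1$. Then $\kappa_j\le N_j/K_j$. The functions $\Phi_j=N_j^{-1}\log|W_j|$ satisfy $\Phi_j\le0$ and $\sup_{B_1}\Phi_j\ge-1$.

Along a subsequence the hypographs of $\Phi_j$ converge. That is, there is an upper semicontinuous $\Phi:B_{100}\to[-\infty,0]$ such that
\begin{enumerate}
\item[(a)] $\limsup\Phi_j(x_j)\le\Phi(x)$ whenever $x_j\to x$;
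\item[(b)] for every $x$ there are $x_j\to x$ with $\Phi_j(x_j)\to\Phi(x)$.
\end{enumerate}
In particular $\max_{\overline{B_1}}\Phi\ge-1$. We claim that $\Phi$ is subharmonic.

Suppose first that a subsequence of $N_j$ has a finite limit, which is at least $c_0$. Then $\kappa_j\to0$. By \eqref{eq:rescaled}, a further subsequence of $W_j$ converges locally uniformly to $(\nabla h,b)$, with $h$ harmonic and $b$ constant. So $\Phi$ is a positive multiple of $\log(4|\partial h|^2+b^2)$, which is subharmonic because $\partial h$ is holomorphic.

Now let $N_j\to\infty$. Suppose that $\varphi$ is smooth, that $\Phi-\varphi$ has a finite local maximum $m$ at $x_0$, and that $\Delta\varphi(x_0)<0$. We first show that
\begin{equation}\label{eq:gradzero}
 \nabla\varphi(x_0)=0.
\end{equation}
After adding a small multiple of $|x-x_0|^2$ to $\varphi$, the maximum is strict. If \eqref{eq:gradzero} fails, apply Lemma~\ref{lem:carleman} with $\psi=-\varphi$, $\tau_j=N_j$ and $V_j=\kappa_j^2\varrho_j$ to the components of $\chi W_j$. Here $\chi$ is a cutoff with small support that equals $1$ near $x_0$. The error $C\kappa_j|W_j|$ in \eqref{eq:rescaled} is absorbed, and for large $j$ we obtain
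\begin{equation}\label{eq:applied}
 \|e^{-N_j\varphi}\chi W_j\|_2\le C\max_{\operatorname{supp}\nabla\chi}e^{-N_j\varphi}\big(|W_j|+|\nabla W_j|\big).
\end{equation}
Since $|\Delta W_j|\le CN_j^2|W_j|$, elliptic estimates give
\[
 |W_j(x)|+N_j^{-1}|\nabla W_j(x)|\le CN_j\|W_j\|_{L^2(B_{1/N_j}(x))}.
\]
By (a), the right side of \eqref{eq:applied} is therefore at most $e^{(m-c)N_j}$ for some $c>0$. By (b), the left side is at least $e^{(m-o(1))N_j}$. This proves \eqref{eq:gradzero}.

We exclude the remaining case by a translation argument from the theory of viscosity solutions; compare \cite{JLM}. Take the maximum at $x_0$ to be strict, and let $B$ be a small closed disk about $x_0$. For small $\xi\in\R^2$, the maximum
\[
 m(\xi)=\max_{x\in B}\big(\Phi(x)-\varphi(x+\xi)\big)
\]
is attained at an interior point $x_\xi$, and $\nabla\varphi(x_\xi+\xi)=0$ by \eqref{eq:gradzero}. Hence $m(\xi')\ge m(\xi)-C|\xi-\xi'|^2$ for all small $\xi,\xi'$, so $m(\cdot)$ is constant. It follows that $\varphi(x_0+\xi)\ge\Phi(x_0)-m(\xi)=\varphi(x_0)$, which contradicts $\Delta\varphi(x_0)<0$. Thus $\Delta\Phi\ge0$ in the viscosity sense, and the claim is proved.

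The constants in the rest of the proof are absolute. Since $\Phi\le0$ and $\max_{\overline{B_1}}\Phi\ge-1$, we have $\|\Phi\|_{L^1(B_{50})}\le C$. The Riesz decomposition in $B_3$ reads
\[
 \Phi(x)=\int\log|x-y|\,d\nu_0(y)+h(x),
\]
where $\nu_0\ge0$ has mass at most $C$ and $|\nabla h|\le C$ in $B_2$. Let $s=1/A$ and $x\in B_1$. Bounding $\sup_{B_s(x)}\Phi$ from below by the mean over $\partial B_{s/2}(x)$, we find
\begin{align*}
 \max_{\overline{B_{100s}(x)}}\Phi-\sup_{B_s(x)}\Phi
 &\le\int\log\frac{|x-y|+100s}{\max(|x-y|,s/2)}\,d\nu_0(y)+Cs\\
 &\le C\int\frac{s}{s+|x-y|}\,d\nu_0(y)+Cs.
\end{align*}
By (a) and (b), for large $j$ the same bound, increased by $s$, holds for $D_{u_j}(Q')/N_j$, where $Q'$ is any child and $x$ is its rescaled center. Also $K_j\kappa_js\le N_js$ and $s\le2s/(s+|x|)$. Hence \eqref{eq:step} holds, in the rescaled variables, with $\nu=CN_j(\nu_0+\delta_0)$. This is a contradiction if $C_1$ is large enough.
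\end{proof}

Fix $0<\e\le1/10$. Let $A=A(\e)$ be large, and take $K$ from Lemma~\ref{lem:step}. From now on a square means $Q_0$ or one of its descendants, and constants may depend on $\e$.

A square $Q$ is \emph{active} for $u$ if $N_u\ge c_0$ on $Q$ and on all its ancestors. Otherwise it is \emph{regular} for $u$. Put $n_u(Q)=N_u(Q)$ in the first case and $n_u(Q)=0$ in the second. Lemma~\ref{lem:small}, applied to $Q$ or to an ancestor, shows that \eqref{eq:regular} holds on every regular square and that
\begin{equation}\label{eq:Dn}
 D_u(Q)\le1+n_u(Q)\qquad\text{for every square }Q.
\end{equation}
We use the same notation for $v$, with $\mu$ in place of $\lambda$.

\begin{corollary}\label{cor:sums}
The sum over all squares of side $\ell$ satisfies
\begin{equation}\label{eq:square}
 \sum_Qn_u(Q)^2\le C\ell^{-\e}\lambda^2.
\end{equation}
Let $\Gamma$ be the graph of a $1$-Lipschitz function in rotated coordinates, and let $Q$ be a square. The sum over the descendants $Q'$ of $Q$ that have side $\ell'$ and meet $\Gamma$ satisfies
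\begin{equation}\label{eq:line}
 \sum_{Q'}n_u(Q')\le(\ell')^{-\e}n_u(Q).
\end{equation}
\end{corollary}

\begin{proof}
Let $Q$ be active. For any $y$, the $i$th largest value of the kernel in \eqref{eq:step} among the $A^2$ children is at most $Ci^{-1/2}$. Among the children that meet $\Gamma$ it is at most $C/i$. Lemma~\ref{lem:step} and Minkowski's inequality give
\[
 \sum_{Q'}n_u(Q')^2\le C\log A\;n_u(Q)^2,\qquad
 \sum_{Q'\cap\Gamma\ne\emptyset}n_u(Q')\le C\log A\;n_u(Q),
\]
with absolute $C$, the sums being over children. For regular $Q$ both sides vanish. Choose $A$ with $C\log A\le A^\e$, iterate, and use \eqref{eq:top}.
\end{proof}

\section{Straightening of nodal lines}\label{sec:straight}

In this section $\eta>0$ is small. We write $F=(1+O(\eta))G$ when $|F-G|\le C\eta|G|$ pointwise. A map $\phi:B_4\to\C$ is a \emph{$\delta$-isometry} if
\begin{equation*}
 |\phi(z)-z|\le\delta,\qquad |\phi(\zeta)-\phi(z)-(\zeta-z)|\le\delta|\zeta-z|\qquad(z,\zeta\in B_4).
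\end{equation*}
For small $\delta$, such a map is a homeomorphism onto an open set, and $\phi(B_1)\subset B_{3/2}\subset\phi(B_2)$.

\begin{lemma}\label{lem:holo}
Let $N\ge\log(1/\eta)$. Let $H$ be holomorphic in $B_{50}$, with $|H|\le1$ and $\sup_{B_3}|H|\ge e^{-N}$.
\begin{enumerate}
\item[(i)] There is a polynomial $P$ of degree at most $CN$ with $H=(1+O(\eta))P$ in $B_5$.
\item[(ii)] There is $r\in[7,8]$ such that $|H(z)|\ge e^{-CN}$ for $r\le|z|\le r+e^{-CN}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Jensen's formula, $H$ has $m\le CN$ zeros $z_j$ in $B_{20}$. Put $P_0=\prod(z-z_j)$ and $H_0=H/P_0$. The maximum principle gives $|H_0|\le1$ in $B_{50}$. Harnack's inequality for $-\log|H_0|$ gives $|H_0|\ge e^{-CN}$ in $B_{10}$. A Taylor polynomial of $H_0$ of degree $CN$ therefore has relative error at most $\eta$ in $B_5$. Multiplying it by $P_0$ proves (i).

By Chebyshev's lower bound for monic polynomials, there is $r\in[7,8]$ with $\prod\big|r-|z_j|\big|\ge4^{-m}$. So $|H|\ge e^{-CN}$ on $\partial B_r$. Since $|H'|\le1$ in $B_{10}$, (ii) follows.
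\end{proof}

We recall three facts about quasiconformal maps \cite[Chapter~5]{AIM}. Every measurable $\beta$ with $\|\beta\|_\infty<1$ is the Beltrami coefficient of a unique quasiconformal homeomorphism of $\C$ fixing $0$ and $1$, which we call normalized. This map depends holomorphically on $\beta$. Every $W^{1,2}_{\rm loc}$ solution of $\bar\partial G=\beta\,\partial G$ in a domain is a holomorphic function of this map (Stoilow factorization).

\begin{lemma}\label{lem:qc}
Let $\phi$ be a normalized quasiconformal map whose Beltrami coefficient $\beta$ satisfies $|\beta|\le\eta$. Fix $z\in\C$, and let $\sigma(\zeta)$ be a continuous branch of $\log\frac{\phi(\zeta)-\phi(z)}{\zeta-z}$ on $\C\setminus\{z\}$. Then
\begin{equation}\label{eq:sigma}
 |\sigma(\zeta)-\sigma(\zeta')|\le C\eta\Big(1+\Big|\log\frac{|\zeta-z|}{|\zeta'-z|}\Big|\Big).
\end{equation}
Moreover, $|\phi(\zeta)-\zeta|\le C\eta$ in $B_{100}$.
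\end{lemma}

\begin{proof}
The branch exists because $\phi$ preserves orientation. For $|t|<1$, let $\phi_t$ be the normalized map with coefficient $t\beta/\eta$. Suppose that $\zeta\ne\zeta'$ and $\frac12\le|\zeta-z|/|\zeta'-z|\le2$. The function
\[
 R(t)=\frac{\phi_t(\zeta)-\phi_t(z)}{\phi_t(\zeta')-\phi_t(z)}
\]
is holomorphic and omits $0$ and $1$. Schottky's theorem bounds $R$ and $1/R$ for $|t|\le1/2$. Hence $e^{\sigma(\zeta)-\sigma(\zeta')}=R(\eta)/R(0)=1+O(\eta)$. By continuity, starting from $\zeta=\zeta'$, we get $|\sigma(\zeta)-\sigma(\zeta')|\le C\eta$. Iteration gives \eqref{eq:sigma}. The last assertion follows from the case $z=0$, $\zeta'=1$.
\end{proof}

Estimate \eqref{eq:sigma} allows $\phi$ to rotate without bound at small scales. The next lemma rules this out for the map that straightens a nodal set.

\begin{lemma}\label{lem:straight}
Let $N\ge\log(1/\eta)$, and assume that $\eta N^2$ is sufficiently small. Let $U\not\equiv0$ be as in \eqref{eq:rescaled}, with $\kappa\le\eta$. Suppose that $U$ has a zero in $B_1$ and that $\sup_{B_{100}}|W|\le e^N\sup_{B_1}|W|$. Then there are a smooth positive function $w$, polynomials $P\ne0$ and $\Pi$ of degree at most $CN$, and a $C\eta N^2$-isometry $\phi$ such that
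\begin{equation}\label{eq:straight}
 2\partial(U/w)=(1+O(\eta))P,\qquad U/w=\re\Pi\circ\phi\qquad\text{in }B_4.
\end{equation}
\end{lemma}

\begin{proof}
Let $w$ solve $\Delta w+\kappa^2\varrho w=0$ in $B_{100}$ with $w=1$ on the boundary. Then $\|w-1\|_{C^1}\le C\eta$, and $Y=U/w$ satisfies $\operatorname{div}(w^2\nabla Y)=0$. Normalize $\sup_{B_{100}}|W|=1$. Since $U$ has a zero in $B_1$,
\begin{equation}\label{eq:Ydoubling}
 \sup_{B_{100}}|\nabla Y|\le C,\qquad \sup_{B_1}|\nabla Y|\ge ce^{-N}.
\end{equation}
The function $F=2w\,\partial Y$ satisfies $\bar\partial F=-(\partial w/w)\overline F$. Let $s$ be the Cauchy transform of $\bar\partial F/F$, taken to be zero where $F=0$ and outside $B_{100}$. Then $|s|\le C\eta$ and $e^{-s}F$ is holomorphic. We apply Lemma~\ref{lem:holo}(i) to a constant multiple of $e^{-s}F$, with $CN$ in place of $N$. This gives $P$ with $2\partial Y=(1+O(\eta))P$ in $B_5$.

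We next construct $\Pi$ and $\phi$. Define $Y^*$ by $\nabla Y^*=w^2(-\partial_2Y,\partial_1Y)$, and put $G=Y+iY^*$. Then
\begin{equation}\label{eq:G}
 \partial G=(1+w^2)\partial Y,\qquad \bar\partial G=(1-w^2)\bar\partial Y .
\end{equation}
So $G=f\circ\phi_1$, where $\phi_1$ is normalized with Beltrami coefficient $O(\eta)$ and $f$ is holomorphic in $\phi_1(B_{100})\supset B_{99}$. By \eqref{eq:Ydoubling} and the interior gradient estimate for $Y$,
\[
 \sup_{B_{50}}|f'|\le C,\qquad \sup_{B_3}|f'|\ge c\osc_{B_2}Y\ge ce^{-N}.
\]
Take the annulus given by Lemma~\ref{lem:holo}(ii) for $f'$. Let $\chi$ be a cutoff that passes from $1$ to $0$ across it, with $|\nabla\chi|\le e^{CN}$. Let $f_1$ be the Taylor polynomial of $f$ of degree $d_1$, and put $\hat f=\chi f+(1-\chi)f_1$. This map is defined on $\C$ and is holomorphic off the annulus. On the annulus,
\[
 |\bar\partial\hat f|+|\partial\hat f-f'|\le e^{CN}2^{-d_1}\le\eta|f'|
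\]
if $d_1$ is a large multiple of $N$. Hence $\hat f\circ\phi_1=\Pi\circ\phi$, where $\phi$ is normalized with Beltrami coefficient $O(\eta)$ and $\Pi$ is entire. The map $\Pi$ is proper of degree at most $d_1$, so it is a polynomial. Since $\phi_1(B_5)\subset B_7$, we have $G=\Pi\circ\phi$ in $B_5$. This proves \eqref{eq:straight}.

It remains to show that $\phi$ is a $C\eta N^2$-isometry. Fix $z\in B_4$ and let $\sigma$ be as in Lemma~\ref{lem:qc}. That lemma gives $e^{\sigma(\zeta)}=1+O(\eta)$ for $1\le|\zeta-z|\le8$. So it suffices to prove
\begin{equation}\label{eq:osc}
 \osc_{0<|\zeta-z|\le1}\sigma\le C\eta N^2 .
\end{equation}
Let $d\le CN$ bound the degrees of $P$ and $\Pi$. Let $E$ consist of the zeros of $P$ and of $\Pi'\circ\phi$. Call a radius $r\in(0,1]$ \emph{free} if
\[
 \Big|\log\frac{r}{|a-z|}\Big|>3\log(d/\eta)\qquad\text{for all }a\in E\setminus\{z\}.
\]
The free radii form at most $CN$ intervals. Their complement has measure at most $CN^2$ with respect to $dr/r$. By \eqref{eq:sigma}, the complement contributes at most $C\eta N^2$ to \eqref{eq:osc}. We show that each interval $I$ of free radii contributes at most $C\eta$.

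Let $\zeta=z+r\xi$, with $r\in I$ and $|\xi|=1$. Each zero of $P$ lies at distance either at most $b=\eta r/d$ or at least $rd/\eta$ from $z$, and this alternative does not depend on $r\in I$. Let $m$ be the number of zeros of the first kind. Factoring $P$, we find $\alpha\ne0$, independent of $\zeta$, such that
\[
 |P(z+t\xi)-\alpha(t\xi)^m|\le|\alpha|\big((1+C\eta)(t+b)^m-t^m\big),\qquad 0\le t\le r.
\]
The integral of the right side over $[0,r]$ is at most $C\eta|\alpha|r^{m+1}/(m+1)$. By \eqref{eq:G}, $|\partial G-P|+|\bar\partial G|\le C\eta|P|$ in $B_5$. Integration along the segment from $z$ to $\zeta$ gives
\begin{equation}\label{eq:first}
 G(\zeta)-G(z)=(1+O(\eta))\frac{\alpha}{m+1}(\zeta-z)^{m+1}.
\end{equation}
By \eqref{eq:sigma} and the definition of a free radius, the zeros of $\Pi'$ satisfy the same alternative with center $\phi(z)$ and radius $|\phi(\zeta)-\phi(z)|$. Integrating $\Pi'$ from $\phi(z)$ to $\phi(\zeta)$, we get
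\begin{equation}\label{eq:second}
 G(\zeta)-G(z)=(1+O(\eta))\frac{\alpha'}{m'+1}\big(\phi(\zeta)-\phi(z)\big)^{m'+1},
\end{equation}
with $\alpha'\ne0$ and $m'$ independent of $\zeta$. Comparing winding numbers in \eqref{eq:first} and \eqref{eq:second} gives $m=m'$. Therefore $e^{(m+1)\sigma}=(1+O(\eta))\alpha/\alpha'$ on the connected set $\{|\zeta-z|\in I\}$, and the oscillation of $\sigma$ there is at most $C\eta$. This proves \eqref{eq:osc}.
\end{proof}

\section{Counting the intersections}\label{sec:count}

The maps that straighten the two nodal sets are different, so B\'ezout's inequality cannot be applied to $u$ and $v$ directly. We straighten one nodal set and use only the gradient of the other function.

\begin{lemma}\label{lem:bezout}
Let $\Pi$ be a nonconstant polynomial of degree at most $d$, and let $P$ be a polynomial of degree at most $d'$, where $d\le d'$. Let $\phi$ be a $\delta$-isometry and $Z=\{\re\Pi\circ\phi=0\}$. Let $Y\in C^1(B_4)$ be real, with $|2\partial Y-P|\le\delta|P|$. Assume that $d'\delta/\theta$ is sufficiently small. Then there are at most $Cdd'$ points $p\in Z\cap B_1$ such that $Z$ is a $C^1$ arc near $p$, with unit tangent $t$, and
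\[
 Y(p)=0,\qquad |\partial_tY(p)|\ge\theta|\nabla Y(p)|>0 .
\]
\end{lemma}

\begin{proof}
Let $R$ be obtained from $P$ by replacing each zero $a\in B_3$ with $\phi(a)$. Comparing the linear factors one at a time, we get
\begin{equation}\label{eq:moved}
 2\partial Y=(1+O(d'\delta))\,R\circ\phi\qquad\text{in }B_2.
\end{equation}
Let $X=\{\re\Pi=0\}$. Where $\Pi'\ne0$, this curve has unit tangent $\xi=i\overline{\Pi'}/|\Pi'|$. Define
\[
 \Theta=\big(\im(R\overline{\Pi'})\big)^2-\tfrac14\theta^2|R\Pi'|^2,\qquad
 S=X\cap B_{3/2}\cap\{\Theta>0\}.
\]
Then $\Theta$ is a real polynomial of degree at most $4d'$. The condition $\Theta>0$ means that $\Pi'\ne0$ and $|\re(R\xi)|>\frac12\theta|R|$.

Let $p$ be one of the points to be counted. The set $X$ is a topological arc near $\phi(p)$, so $\Pi'(\phi(p))\ne0$. Since $\phi$ turns chords by $O(\delta)$, we have $t=\pm\xi+O(\delta)$. As $\partial_tY=\re(2t\,\partial Y)$, \eqref{eq:moved} shows that $\phi(p)\in S$.

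Parametrize a component of $S$ by $\omega(s)$ with $\omega'=\xi$. The curve $z(s)=\phi^{-1}(\omega(s))$ is Lipschitz, and $z'=(1+O(\delta))\xi$ almost everywhere. By \eqref{eq:moved},
\[
 \frac{d}{ds}Y(z(s))=\re(R\xi)+O(d'\delta)|R|\qquad\text{for almost every }s.
\]
The right side has a constant strict sign. So each component of $S$ is an open arc and contains $\phi(p)$ for at most one $p$.

We count these arcs by their ends. At a zero of $\Pi'$ of order $k$, the curve $X$ has at most $2k+2$ branches. These zeros account for at most $4d$ ends. Any other point is an end of at most two arcs. By the maximum principle $X$ does not contain $\partial B_{3/2}$, so it meets this circle in at most $2d$ points. Every remaining end is a common zero of $\Theta$ and of an irreducible factor of $\re\Pi$ that vanishes on the arc. This factor does not divide $\Theta$, because $\Theta>0$ on the arc. By B\'ezout's inequality there are at most $4dd'$ such points.
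\end{proof}

Put $T=\mu/\theta$. Decreasing $\theta$ by a constant factor, we may assume that $T$ is large. Let $\ell_*$ be the power of $1/A$ in $(T^{-10}/A,T^{-10}]$, and put
\[
 \eta=T^{-9},\qquad L=\log(1/\eta).
\]
Squares of side $\ell_*$ are called \emph{terminal}. There are at most $CL$ generations of squares of side at least $\ell_*$.

\begin{corollary}\label{cor:terminal}
For every terminal square $Q$,
\begin{equation}\label{eq:terminal}
 \#\big(\I_\theta(u,v)\cap Q\big)\le C\,(n_u(Q)+L)(n_v(Q)+L).
\end{equation}
If $\Gamma$ is, in rotated coordinates, the graph of a fixed smooth function on $\R$ with bounded derivatives, then
\begin{equation}\label{eq:terminalcurve}
 \#\big(\J_\theta(\Gamma,v)\cap Q\big)\le C\,(n_v(Q)+L).
\end{equation}
\end{corollary}

\begin{proof}
We may assume that the set to be counted is not empty. Rescale $Q$. We have $\lambda\ell_*\le\mu\ell_*\le\eta$. By \eqref{eq:square}, both $n_u(Q)+L$ and $n_v(Q)+L$ are at most $T^2$. In view of \eqref{eq:Dn}, Lemma~\ref{lem:straight} applies to $u$ and to $v$ with these two values of $N$.

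A zero of $u$ or $v$ at which its gradient vanishes is a zero of the corresponding polynomial $P$, so there are at most $C(n_u(Q)+n_v(Q)+L)$ of them. For the other points of $\I_\theta(u,v)$ we use Lemma~\ref{lem:bezout}. We take $\Pi$ and $\phi$ from the eigenfunction with the smaller $N$, and $P$ and $Y=U/w$ from the other one. The hypothesis holds because $d'\delta\le C\eta T^6=CT^{-3}$ and $\theta\ge1/T$. This proves \eqref{eq:terminal}.

The rescaled curve $\Gamma$ has curvature at most $C\ell_*$. In coordinates adapted to its tangent at a point of $B_1$, its part in $B_4$ lies on a graph $y=\gamma(x)$ with $|\gamma|+|\gamma'|\le C\eta$. The map $(x,y)\mapsto(x,y-\gamma(x))$ is a $C\eta$-isometry taking it into a line. So \eqref{eq:terminalcurve} follows in the same way, with $d=1$.
\end{proof}

We say that $\Gamma$ is \emph{flat at scale $\ell$} if, in rotated coordinates, it is the graph of a function $\gamma$ on an interval, with $|\gamma'|\le1$ and $|\gamma^{(k)}|\le C_k\ell^{1-k}$ for $k\ge2$. It is then flat at all smaller scales.

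Suppose that $Q$ is regular for $u$ and contains a zero $p$ of $u$. Then $W_u(p)=(\nabla u(p),0)$. By \eqref{eq:regular} and the implicit function theorem, $\{u=0\}\cap Q$ lies in one nodal arc, which is flat at the scale of $Q$ and on which $\nabla u\ne0$.

\begin{lemma}\label{lem:arc}
Let $Q$ be a square of side at least $\ell_*$. Suppose that $Q$ is regular for $u$ and $\Gamma$ is the nodal arc above, or that $\Gamma$ is a fixed graph as in Corollary~\ref{cor:terminal} with slope at most $1$. Then
\begin{equation*}
 \#\big(\J_\theta(\Gamma,v)\cap Q\big)\le CT^{12\e}\big(1+n_v(Q)\big).
\end{equation*}
\end{lemma}

\begin{proof}
First let $Q'\subset Q$ be a square of side $\ell$ that is regular for $v$. We claim that
\begin{equation}\label{eq:yomdin}
 \#\big(\J_\theta(\Gamma,v)\cap Q'\big)\le C\theta^{-\e}.
\end{equation}
Let $p$ be a point of this set, and take it as the origin of the rotated coordinates. By \eqref{eq:regular}, $\nabla v(p)\ne0$. Put
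\[
 h(x)=\frac{v(\ell x,\gamma(\ell x))}{\ell\,|\nabla v(p)|}
\]
on the part of $[-2,2]$ where it is defined. Then $|h^{(k+1)}|\le C_k$, and the points to be counted are zeros of $h$ with $|h'|\ge\theta/2$. If $k+1$ of them lie in an interval of length $r$, then Rolle's theorem gives $|h'|\le C_kr^k$ there. So $r\ge c_k\theta^{1/k}$. Taking $k\ge1/\e$ proves \eqref{eq:yomdin}.

This settles the case where $Q$ is regular for $v$. Otherwise subdivide $Q$, keep the squares that meet $\Gamma$, and stop at a square when it is regular for $v$ or terminal. By \eqref{eq:line}, the sum of $n_v$ over the squares kept in any one generation is at most $CT^{10\e}n_v(Q)$.

Each regular stopping square has an active parent that meets $\Gamma$, and $n_v\ge c_0$ on that parent. So there are at most $CLT^{10\e}n_v(Q)$ regular stopping squares, and \eqref{eq:yomdin} applies to each. On an active terminal square $Q'$, Corollary~\ref{cor:terminal} gives the bound $CL^2n_v(Q')$. In the nodal case we use here that $n_u(Q')=0$ and that $\J_\theta(\Gamma,v)$ agrees with $\I_\theta(u,v)$ in $Q$. The total is at most $C(L\theta^{-\e}+L^2)T^{10\e}n_v(Q)$, which proves the lemma.
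\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
Cut $\Gamma$ into finitely many arcs, each of which lies in the square $Q_0$ of a chart and is a graph of slope at most $1/2$. Extend each to a smooth graph over $\R$ with bounded derivatives and slope at most $1$. Lemma~\ref{lem:arc} with $Q=Q_0$, together with \eqref{eq:top}, gives the bound $CT^{12\e}\mu$. Since $\e$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to count the points in $Q_0$, which is active for $u$ by \eqref{eq:top}. Subdivide $Q_0$, and stop at a square when it is regular for $u$ or terminal.

Let $\mathcal R$ be the family of regular stopping squares of one generation. Their parents are active, so $\#\mathcal R\le CT^{10\e}\lambda^2$ by \eqref{eq:square}. The Cauchy--Schwarz inequality and \eqref{eq:square} for $v$ give
\[
 \sum_{Q\in\mathcal R}\big(1+n_v(Q)\big)
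 \le\#\mathcal R+(\#\mathcal R)^{1/2}\big(CT^{10\e}\mu^2\big)^{1/2}\le CT^{10\e}\lambda\mu .
\]
By Lemma~\ref{lem:arc}, the regular stopping squares of all generations contain at most $CLT^{22\e}\lambda\mu$ points of $\I_\theta(u,v)$.

The other stopping squares are terminal and satisfy $n_u(Q)\ge c_0$. By \eqref{eq:terminal} and \eqref{eq:square}, they contain at most
\[
 CL^2\sum_Q\big(n_u(Q)^2+n_u(Q)n_v(Q)\big)\le CL^2T^{10\e}\lambda\mu
\]
points. Hence $\#\I_\theta(u,v)\le CT^{23\e}\lambda\mu$. Replacing $\e$ by $\e/23$ gives \eqref{eq:main}.
\end{proof}

\section{Tangencies and higher dimensions}\label{sec:examples}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
(i) Let $m\ge4$ and $g_t=(1+t\sin y\cos mx)(dx^2+dy^2)$. Consider the functions that are $2\pi/m$-periodic in $x$ and invariant under $y\mapsto\pi-y$. In this class, $1$ and $9$ are simple eigenvalues for $g_0$, with eigenfunctions $\sin y$ and $\sin3y$. They continue to eigenfunctions $u_t,v_t$ of $g_t$ that depend analytically on $t$.

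The first variations of the eigenvalues vanish, because $\cos mx$ has mean zero. The derivatives at $t=0$ therefore satisfy
\[
 (\Delta+1)\dot u=-\sin^2y\cos mx,\qquad (\Delta+9)\dot v=-9\sin y\sin3y\cos mx .
\]
Solving these equations gives $\dot u(x,0)=a\cos mx$ and $\dot v(x,0)=3b\cos mx$, where
\[
 a=\frac{2}{(m^2-1)(m^2+3)}<b=\frac{18}{(m^2-5)(m^2+7)} .
\]
Near $y=0$, the nodal lines of $u_t$ and $v_t$ are the graphs of $-ta\cos mx$ and $-tb\cos mx$, up to errors $O(t^2)$ in $C^1$. For small $t\ne0$ they cross transversally at $2m$ points.

(ii) We use a metric that depends on one variable, as in \cite{BLS}. Let $F$ be a smooth positive function on $\Tor$ such that $F''<F$ and $F-1$ has infinitely many simple zeros. For example, $F-1$ may be a small multiple of a cutoff of $e^{-1/x^2}\sin(1/x)$. On $\Tor^3$ put
\[
 g=\Big(1-\frac{F''(x)}{F(x)}\Big)(dx^2+dy^2)+dz^2 .
\]
The functions
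\[
 u_1=F(x)\sin y,\qquad u_2=\sin z,\qquad u_3=F(x)\cos y-\cos z
\]
satisfy $-\Delta_gu_i=u_i$. If $x_0$ is a simple zero of $F-1$, they vanish at $(x_0,0,0)$. Their differentials there are $dy$, $dz$ and $F'(x_0)\,dx$, which are nonzero and pairwise orthogonal. For $n>3$, take the product with a flat $\Tor^{n-3}$ and add the sines of the new coordinates.
\end{proof}

\begin{remark}\label{rmk:coarse}
The product bound also fails in higher dimensions for the coarse count. Let $f_1,\dots,f_n$ be $L^2$-normalized sums of eigenfunctions with frequencies at most $\lambda_1,\dots,\lambda_n\ge1$. Conjecture~1.6 of \cite{BPPPSS} implies that, for fixed $\delta$, only $O(\lambda_1\cdots\lambda_n)$ components of $\{\sum f_i^2<\delta^2\}$ contain a common zero. On the flat $\Tor^3$, take $f_1=f_2$ proportional to $\sin x$, and $f_3=c(\cos ky+\cos kz-1)$. The normalizing constant $c>0$ does not depend on $k$. We have $|f_3|\ge c$ wherever $\cos ky=-1$ or $\cos kz=-1$. These walls bound $k^2$ cells, each containing a common zero, while the conjecture with $\delta=c$ allows $O(k)$. So for $n=3$ the conjecture is false as stated.
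\end{remark}

\end{document}
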